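\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{Def}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\Jr}{\mathcal J_{red}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Nodeless waves to nonlinear Dirac equation]{Uniqueness and nondegeneracy of nodeless waves to nonlinear Dirac equation at every frequency}
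\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}:
{\small We study the equation
\[
-ic\sum_{k=1}^3\alpha_k\partial_ku+mc^2\beta u-|u|^{p-2}u=\omega u\quad\text{in }\R^3,\qquad 2<p\le 3,
\]
without assuming that the speed of light is large. For $p<3$ we prove that every $\omega\in(-mc^2,mc^2)$ carries exactly one nodeless wave of lowest angular momentum, up to symmetries. For $p=3$ this holds if $\omega>-mc^2/2$, and otherwise there is none. The wave is nondegenerate with respect to all perturbations, symmetric or not, and has Morse index one. It is therefore a strict local minimizer of the action modulo symmetries. For $p<3$, the ground states of the nonrelativistic regime continue across the whole gap without turning points or symmetry-breaking bifurcations. We also show that any ground state with radial density is this wave. We do not decide whether ground states have radial density at every frequency.}

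\tableofcontents

\section{Introduction}

Much of the theory of solitary waves for the nonlinear Schr\"odinger equation rests on two facts: the positive solution is unique, and its linearization has no kernel beyond the symmetries \cite{Kwong,Weinstein}. This paper proves the corresponding facts for the three-dimensional nonlinear Dirac equation
\begin{equation}\label{NDE}\tag{$\mathrm{NDE}_\omega$}
\mathscr D_cu-|u|^{p-2}u=\omega u,\qquad u:\R^3\to\C^4 .
\end{equation}
Here $\mathscr D_c=-ic\alpha\cdot\nabla+mc^2\beta$, the Dirac matrices are in the standard representation, $2<p\le3$ and $|\omega|<mc^2$. By a \emph{solution} we mean a nonzero $u\in H^1\cap L^\infty$. Solutions are of class $C^1$ and vanish at infinity. For $p<3$, the usual bootstrap puts every nonzero weak solution in $H^{1/2}$ into this class.

\subsection{Ground States and Nodeless Waves}
Let $H^{1/2}(\R^3,\C^4)=E^+\oplus E^-$ be the splitting into the positive and negative spectral subspaces of $\mathscr D_c$. The action, the reduced action and the reduced Nehari manifold are
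\[
\J(u)=(u,(\mathscr D_c-\omega)u)_{L^2}-\frac2p\int_{\R^3}|u|^p,\qquad
\Jr(h)=\max_{k\in E^-}\J(h+k)\quad(h\in E^+),
\]
\[
\mathcal N=\{h\in E^+\setminus\{0\}:\Jr'(h)[h]=0\}.
\]
Since $\J$ is $C^2$ and uniformly concave along $E^-$, the functional $\Jr$ is $C^2$.

\begin{Def}
\begin{enumerate}
\item A solution $u$ is an \emph{action ground state} if $u^+$ minimizes $\Jr$ on $\mathcal N$.
\item The \emph{Morse index} of a solution $u$ is the negative index of $\Jr''(u^+)$.
\item A \emph{nodeless wave} is a solution of the form
\begin{equation}\label{ansatz}
u(x)=\begin{pmatrix}v(r)\,\mathbf e\\ i\,w(r)(\sigma\cdot\hat x)\,\mathbf e\end{pmatrix},\qquad r=|x|,\quad \hat x=x/r,
\end{equation}
with $\mathbf e\in\C^2$, $|\mathbf e|=1$, real profiles $v,w$, and $v>0$.
\end{enumerate}
\end{Def}

The linearization of \eqref{NDE} at a solution $u$ is the real-linear operator
\[
L_uh=(\mathscr D_c-\omega-|u|^{p-2})h-(p-2)|u|^{p-4}\langle u,h\rangle u,\qquad h\in H^1,
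\]
where $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product.

Chen, Ding and Guo \cite{CDG} showed that the ground states of \eqref{NDE} converge to Schr\"odinger ground states as $c\to\infty$ with $mc^2-\omega$ fixed. They point out that nondegeneracy was not available for this equation. After scaling, their regime is the edge $\omega/mc^2\to1$ of the gap. We ask what happens in the rest of it.

\begin{question}\label{Q}\normalfont
Let $c>0$ and $\omega\in(-mc^2,mc^2)$ be arbitrary.
\begin{enumerate}
\item Is there a nodeless wave, and is its profile unique?
\item Is it nondegenerate, or can solutions without symmetry bifurcate from it?
\item How is it related to the ground states?
\end{enumerate}
\end{question}

\begin{remark}
\begin{itemize}
\item[(a)] On question (1): for $p<3$, ground states are obtained by variational methods \cite{Ding,DGPV}. Waves of the form \eqref{ansatz} were constructed by shooting for the Soler nonlinearity in \cite{CV,BCDM}, and for the planar cubic equation in \cite{Borrelli}. These are existence results. Uniqueness throughout the gap is known in dimension one, where the solution is explicit \cite{DGPV}. The ground states of the massless critical equation are classified in \cite{BMW}.
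\item[(b)] On question (2): the closest results we know concern the nonrelativistic regime. Lewin and Rota Nodari \cite{LRN} proved uniqueness and nondegeneracy for a nonrelativistic nucleon equation and used them to construct relativistic solutions. Boussa\"id and Comech \cite{BC} describe the Soler waves near $\omega=mc^2$. Following Lenzmann \cite{Lenzmann}, Chen, Guo and Zeng \cite{CGZ} recently proved uniqueness and nondegeneracy of Dirac--Coulomb ground states for large $c$. In all these works the relativistic problem is treated as a perturbation of a nonrelativistic one.
\item[(c)] On question (3): Dolbeault, Gontier, Pizzichillo and Van Den Bosch \cite{DGPV} met \eqref{NDE} when minimizing the lowest Dirac eigenvalue over potentials of given Lebesgue norm. They ask whether the optimal potential $|u|^{p-2}$ is radial, and whether $u$ has the lowest angular momentum and the fewest oscillations. They give numerical evidence for both.
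\end{itemize}
\end{remark}

\subsection{Main Results}
Set $I_p=(-mc^2,mc^2)$ for $2<p<3$ and $I_3=(-mc^2/2,mc^2)$. In the theorems below, $p\in(2,3]$ and $m,c>0$ are arbitrary unless stated otherwise.

\begin{theorem}[Existence and uniqueness]\label{T1}\normalfont
Let $|\omega|<mc^2$. Then \eqref{NDE} has a nodeless wave if and only if $\omega\in I_p$, and in that case the profile $(v,w)$ is unique. Moreover, $w>0$ on $(0,\infty)$, and $v^2+w^2$ is strictly decreasing and decays exponentially.
\end{theorem}

For $\omega\in I_p$, let $u_\omega$ be the nodeless wave with $\mathbf e=(1,0)^T$. Let $\mathcal O_\omega\cong\R^3\times S^3$ be the set of all translates of all nodeless waves.

\begin{theorem}[Nondegeneracy and Morse index]\label{T2}\normalfont
For every $\omega\in I_p$, the kernel of $L_{u_\omega}$ in $H^1(\R^3,\C^4)$ is the six-dimensional tangent space of $\mathcal O_\omega$ at $u_\omega$. The Morse index of $u_\omega$ is one.
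\end{theorem}

The next theorem assumes no ansatz for the spinor.

\begin{theorem}[Solutions with radial density]\label{T3}\normalfont
Let $|\omega|<mc^2$, and let $u$ be a solution of Morse index one such that $|u|$ is radial. Then $u$ is a nodeless wave. In particular, every action ground state with radial density belongs to $\mathcal O_\omega$.
\end{theorem}

\begin{theorem}[The global branch]\label{T4}\normalfont
\begin{enumerate}
\item The map $I_p\ni\omega\mapsto u_\omega\in H^1$ is $C^1$. The set $\{(\omega,u):\omega\in I_p,\ u\in\mathcal O_\omega\}$ is a connected component, and an open subset, of the set of all solutions in $I_p\times H^1$.
\item Let $\omega\in I_p$ and $\mathcal O_\omega^+=\{u^+:u\in\mathcal O_\omega\}$. There is $\nu>0$ such that
\[
\Jr(h)\ge\J(u_\omega)+\nu\dist_{H^{1/2}}(h,\mathcal O_\omega^+)^2
\]
for all $h\in\mathcal N$ with $\dist_{H^{1/2}}(h,\mathcal O^+_\omega)<\nu$.
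\item If $p<3$, $\lambda>0$, $\omega=mc^2-\lambda$ and $c$ is large, then $\mathcal O_\omega$ is the set of action ground states.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] We do not prove that $u_\omega$ is a \emph{global} minimizer for every $\omega$. So the symmetry question of \cite{DGPV} is not settled here. Theorem \ref{T3} reduces the identification and the uniqueness of ground states to the radial symmetry of $|u|$. Theorem \ref{T4} shows that this symmetry cannot be lost through a bifurcation from the branch.
\item[(b)] Theorem \ref{T4}(3) is a routine perturbation argument in the spirit of \cite{Lenzmann,CGZ}. We include it only to show that the branch starts at the ground states of \cite{CDG}. Nothing else in the paper is perturbative.
\end{itemize}
\end{remark}

The uniqueness proof follows the scheme of Coffman, Kwong and McLeod \cite{Coffman,Kwong,McLeod}: one determines the behavior of the derivative of the solution with respect to its initial value. We do this in polar coordinates $(v,w)=\rho(\cos\theta,\sin\theta)$, by comparing the variation of $\theta$ with $r\rho^{p-2}$. Everything then depends on one pointwise inequality for a Pohozaev function (Proposition \ref{key}). For Pohozaev functions in scalar uniqueness proofs, see \cite{SW}.

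For nondegeneracy, the Perron--Frobenius argument of the scalar theory is not available, because a change of the density is coupled to a rotation of the spin. We eliminate the lower component, as in the min-max principle of \cite{DES}. We then write the second variation as a sum of squares plus a form that involves only the spin rotation (Lemma \ref{squares}). The function $rw$ turns out to be a strict supersolution for that form at every frequency.

\medskip
\noindent{\bf Outline of the paper.} Section \ref{S2} collects the tools. Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{S3}, \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item $\eps=p-2\in(0,1]$, \ $q=p/(p-2)\ge3$, \ $\delta=1-3/q\in[0,1)$;
\item all function spaces are regarded as real vector spaces;
\item $\nabla_S$ is the gradient on the unit sphere;
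\item a prime on a radial function means $d/dr$;
\item the \emph{null space} of a quadratic form is the kernel of the associated bilinear form;
\item $C$ is a positive constant whose value may vary.
\end{itemize}

\section{Preliminary Results}\label{S2}

The substitution $u(x)=(mc^2)^{1/\eps}\tilde u(mcx)$ reduces \eqref{NDE} to $m=c=1$, with frequency $\omega/mc^2$. We use this normalization until the last proof of the paper, and write $\mathscr D=\mathscr D_1$. Define $\theta_\infty\in(0,\pi/2)$ by $\cos2\theta_\infty=\omega$, and put $\kappa=\sin2\theta_\infty=\sqrt{1-\omega^2}$.

\subsection{Quaternions and the Morse index}
The matrices $e_j=-i\sigma_j$ generate the quaternions $\HH$, and $\mathbf q\mapsto\mathbf q\,(1,0)^T$ is an isometry of $\HH$ onto $\C^2$. We use it to identify the two spaces, and we identify $x\in\R^3$ with $\sum x_je_j$. Then $D=-i\sigma\cdot\nabla=\sum e_j\partial_j$. For $f=f_0+\mathbf f$, with real part $f_0$ and vector part $\mathbf f$,
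\begin{equation}\label{Df}
Df=-\dive\mathbf f+\nabla f_0+\curl\mathbf f .
\end{equation}
Given a solution $u=(\phi,\chi)$, set
\[
\rho=|u|,\qquad V=\rho^\eps,\qquad a=V+\omega+1,\qquad b=V+\omega-1 .
\]
Equation \eqref{NDE} reads $D\phi=a\chi$, $D\chi=b\phi$. It is invariant under $u\mapsto u(\cdot-y)\mathbf q$ for $y\in\R^3$ and $|\mathbf q|=1$. The wave \eqref{ansatz} becomes $(v,-w\hat x)\mathbf q$. Thus $\mathcal O_\omega$ is an orbit of this action, with tangent space $\spn\{\partial_ju_\omega,\,u_\omega e_j:j=1,2,3\}$.

The quadratic form of $L_u$ is $\mathfrak q=\mathfrak q_V-\mathfrak b$, where for $h=(f,k)$
\[
\mathfrak q_V(h)=\int 2\langle Df,k\rangle-b|f|^2-a|k|^2,\qquad \mathfrak b(h)=\eps\int V\rho^{-2}\langle u,h\rangle^2 .
\]
These forms are defined on $H^{1/2}(\R^3,\C^4)$ and also on $H^1(\R^3,\HH)\times L^2(\R^3,\HH)$. For $f\in H^1(\R^3,\HH)$ put
\[
Q(f)=\max_{k\in L^2}\mathfrak q(f,k),\qquad Q_V(f)=\max_{k\in L^2}\mathfrak q_V(f,k)=\int\frac{|Df|^2}a-b|f|^2 .
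\]

\begin{lemma}\label{index}
Let $u=(\phi,\chi)$ be a solution.
\begin{enumerate}
\item The negative index of $Q$ is the Morse index of $u$. The maps $h=(f,k)\mapsto f$ and $h\mapsto h^+$ are isomorphisms from $\ker L_u$ onto the null spaces of $Q$ and of $\Jr''(u^+)$.
\item $Q(f)\le Q_V(f)$, with equality only if $\mathfrak b(f,Df/a)=0$. Moreover, $Q(\phi)<0$ and $\Jr''(u^+)[u^+,u^+]<0$.
\item An action ground state has Morse index one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $L_u=H_0-B$, where $H_0=\mathscr D-\omega$ and $B\ge0$ is a bounded multiplication operator. Let $X_1\oplus X_2$ be either $E^+\oplus E^-$ or $H^1(\R^3,\HH)\oplus L^2(\R^3,\HH)$. The reduced form $h_1\mapsto\max_{h_2}\mathfrak q(h_1+h_2)$ is $\frac12\Jr''(u^+)$ in the first case and $Q$ in the second.

In both cases, if $\mathfrak h$ is the form of $H_0$, then $-\mathfrak h$ is coercive on $X_2$ and $\max_{h_2}\mathfrak h(h_1+h_2)$ is coercive on $X_1$. Consider on $X_1\times L^2$ the quadratic form
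\[
(h_1,y)\mapsto\max_{h_2}\big[\mathfrak h(h)-2(B^{1/2}h,y)_{L^2}+\|y\|_{L^2}^2\big],\qquad h=h_1+h_2 .
\]
It is coercive on each of the two factors, so minimizing over either factor preserves its negative index. Minimizing over $y$ gives the reduced form, since the bracket is convex in $y$ and concave in $h_2$. Minimizing over $h_1$ gives
\[
\|y\|^2_{L^2}-(y,B^{1/2}H_0^{-1}B^{1/2}y)_{L^2},
\]
which does not depend on the splitting. So the two indices agree.

Next, $h_1$ is in the null space of the reduced form exactly when $h=h_1+h_2$, with the maximizing $h_2$, solves $L_uh=0$ weakly. In that case $h=H_0^{-1}Bh\in H^1$.

(2) The first claim holds because $\mathfrak b\ge0$ and $k=Df/a$ is the only maximizer of $\mathfrak q_V(f,\cdot)$. Since $Q_V(\phi)=0$ and $\mathfrak b(u)>0$, we get $Q(\phi)<0$. Likewise $\mathfrak q(u+k)=\mathfrak q_V(k)-\mathfrak b(u+k)<0$ for all $k\in E^-$.

(3) By (2), $\mathcal N$ is a $C^1$ hypersurface near $u^+$, with tangent space
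\begin{equation}\label{tangent}
\{h\in E^+:\Jr''(u^+)[u^+,h]=0\}.
\end{equation}
By minimality, the Hessian is nonnegative on this hyperplane. It is negative on $u^+$.
\end{proof}

\subsection{The radial system}
For \eqref{ansatz}, the equation becomes
\begin{equation}\label{ode}
v'=-aw,\qquad w'+\frac2rw=bv,\qquad v(0)=\gamma>0,\quad w(0)=0 .
\end{equation}
The equivalent integral equations have a unique local solution, which is $C^1$ in $(\gamma,\omega)$. The function
\[
\mathcal H=\frac2p\rho^p+\omega\rho^2-v^2+w^2\qquad\text{satisfies}\qquad \mathcal H'=-\frac{4aw^2}r\le0 .
\]
Hence the solution is global and bounded. By uniqueness, $\rho$ never vanishes.

Write $v=\rho\cos\theta$ and $w=\rho\sin\theta$ with $\theta(0)=0$, and set
\[
T=\frac{\sin2\theta}{2r},\qquad z=\sin2\theta+\frac2r\sin^2\theta,\qquad g=\cos2\theta+2T .
\]
Then
\begin{equation}\label{polar}
\rho'=-z\rho,\qquad \theta'=V+\omega-g,\qquad \partial_\theta z=2g,\qquad \partial_\theta g=\frac2r-2z=\frac{(r^2\rho^2)'}{r^2\rho^2}.
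\end{equation}
We shall also use
\[
P=\frac Vq-\theta',\qquad \tau=T-\theta',\qquad N=r^3\rho^2P .
\]
The functions $T$, $P$ and $\tau$ are continuous at $r=0$, and $\tau(0)=0$.

\begin{lemma}
Every solution of \eqref{ode} satisfies
\begin{align}
N'&=r^2\rho^2(3P-2\tau)=r^2\rho^2(\cos2\theta-\omega-\delta V),\label{poh}\\
\big(r^3\rho^2(P+T)\big)'&=r^2\rho^2\big[V(\cos2\theta-\delta)-2(1+\omega)\sin^2\theta\big].\label{poh2}
\end{align}
\end{lemma}

\begin{proof}
Differentiating the equation for $\theta$ and using \eqref{polar} gives $(r^2\rho^2\theta')'=r^2\rho^2(V'+2T/r)$. Also $(r^3\rho^p/q)'=r^2\rho^2(3V/q+rV')$. Therefore
\[
N'=r^2\rho^2(3V/q-\theta'-2T),
\]
which is \eqref{poh}. For \eqref{poh2}, add the identity
\[
(r^3\rho^2T)'=(r^2vw)'=r^2\rho^2\big((V+\omega)\cos2\theta-1\big).\qedhere
\]
\end{proof}

Split the initial values $\gamma\in(0,\infty)$ into three sets:
\begin{gather*}
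\Gamma_+=\{\gamma:v\text{ has a zero}\},\\
\Gamma_-=\{\gamma:\text{for some }r\ge0,\ v>0\text{ on }[0,r]\text{ and }\mathcal H(r)<0\},
\end{gather*}
and their common complement $\Gamma_0$. At a zero of $v$ we have $v'\ne0$ and $\mathcal H>0$. So $\Gamma_+$ and $\Gamma_-$ are disjoint, and both conditions are open in $(\gamma,\omega)$. Small values of $\gamma$ belong to $\Gamma_-$.

\begin{lemma}\label{shoot}
The profiles of nodeless waves are the solutions with $\gamma\in\Gamma_0$. For these, $0<\theta<\pi/2$ and $\rho'<0$ on $(0,\infty)$. Moreover,
\[
\theta\to\theta_\infty,\qquad z\to\kappa,\qquad rP\to0\qquad\text{as }r\to\infty .
\]
\end{lemma}

\begin{proof}
For a nodeless wave, $\mathcal H$ decreases to $0$, so $\gamma\in\Gamma_0$.

Conversely, let $\gamma\in\Gamma_0$, so that $v>0$ and $\mathcal H\ge0$. At any zero of $w$, including $r=0$, this gives $\frac2pV\ge1-\omega$. Hence $b>0$ and $w'>0$ there. It follows that $w>0$, $0<\theta<\pi/2$ and $z>0$ on $(0,\infty)$.

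Suppose that $\rho$ had a positive limit. Then $\sin2\theta\in L^1$, and since $\theta'$ is bounded, $\theta$ would tend to $0$ or to $\pi/2$. In the second case $\theta'$ would have a positive limit, which is absurd. In the first case $V\to1-\omega$, so $\mathcal H$ would have a negative limit. Hence $\rho\to0$.

If $V+1/r\le s$ on $[R,\infty)$, then
\begin{equation}\label{trap}
|\cos2\theta-\omega|\le s\quad\text{on }[R,\infty).
\end{equation}
Otherwise the equation $\theta'=\omega-\cos2\theta+V-2T$ would drive $\theta$ out of $(0,\pi/2)$. Thus $\theta\to\theta_\infty$ and $z\to\kappa$. So $\rho$ decays exponentially, and $(v,w)$ gives a nodeless wave. Finally, integrating \eqref{poh} from $r$ to $\infty$ gives $N=o(r^2\rho^2)$.
\end{proof}

\section{Existence and uniqueness of nodeless waves}\label{S3}

\subsection{The key inequality}
In this subsection $\gamma\in\Gamma_0$.

\begin{proposition}\label{key}
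$gP<T$ on $(0,\infty)$.
\end{proposition}

The function $g$ may change sign, so we bound $P$ from both sides.

\begin{lemma}\label{lower}
$P>-T$ wherever $\cos2\theta\le0$.
\end{lemma}

\begin{proof}
Suppose that $\cos2\theta\le0$ and $P+T\le0$ at some $r_0$. At any point where these two inequalities hold, $\theta'\ge V/q+T>0$ and the right side of \eqref{poh2} is negative. So both inequalities persist on $[r_0,\infty)$. There $r^3\rho^2(P+T)$ is nonpositive and strictly decreasing. This is impossible, since it tends to $0$.
\end{proof}

\begin{lemma}\label{upper}
On $(0,\infty)$,
\[
P\le\Pi:=\frac T{1+g}=\frac{\sin^2\theta}{rz}=\frac1{2(1+r\cot\theta)} .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the equation for $\Pi-P$.} The function $\Pi$ is continuous on $[0,\infty)$, with values in $(0,\frac12)$. Put
\[
d=\frac12-\Pi,\qquad A=\frac2pV+1+\omega .
\]
Then $A>0$, and $A'<0$ for $r>0$. By \eqref{polar}, $1+g=A+P$. Hence
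\begin{equation}\label{alg}
T=\Pi(A+P),\qquad \sin^2\theta=1-d(A+P),\qquad \tau=P+\Pi(A+P)-\frac\eps2(A-1-\omega).
\end{equation}
Using $(r\cot\theta)'=r\tau/\sin^2\theta$ and \eqref{poh}, we find
\begin{equation}\label{derivs}
\frac r2\Pi'=-\frac{d\,\tau}{A+P},\qquad \frac r2P'=\frac P\Pi\sin^2\theta-\tau .
\end{equation}
Define the following functions of the two variables $(A,\Pi)$:
\begin{gather*}
s=A+\Pi,\qquad k=\frac ds,\qquad \bar y=1-ds,\qquad \bar\tau=\Pi(1+s)-\frac\eps2(A-1-\omega),\\
Z=\bar\tau(1-k)-\bar y .
\end{gather*}
By \eqref{alg} and \eqref{derivs},
\begin{align}
&\tfrac r2(\Pi-P)'=Z&&\text{where }P=\Pi,\label{touch}\\
&\tau\ge\bar\tau\quad\text{and}\quad\bar y\ge\sin^2\theta&&\text{where }P\ge\Pi .\label{bars}
\end{align}

\emph{Step 2: $Z\ge0$ implies $k<1$.} If $k\ge1$, then $s\le d<\frac12$, so $\bar y>\frac34$. Also $\bar\tau\ge-s/2$, so $\bar\tau(1-k)\le sk/2<\frac14$. Hence $Z<0$.

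\emph{Step 3: along the solution, $dZ/dr<0$ at every $r>0$ where $P\ge\Pi$ and $Z\ge0$.} At such a point $k<1$ and $\bar y>0$, so $\tau\ge\bar\tau>0$. Then $\Pi'<0$ by \eqref{derivs}, and we know that $A'<0$. Since $\eps\le1$, we have $\Pi-\eps/2\ge-d$. Therefore
\begin{align*}
\partial_AZ&=\Big(\Pi-\frac\eps2\Big)(1-k)+\frac{\bar\tau k}s+d\ \ge\ dk+\frac{\bar\tau k}s>0,\\
\partial_\Pi Z&=(1+\Pi)(1-k)+\frac{\bar\tau(1+k)}s>0 .
\end{align*}
This proves the claim.

\emph{Step 4.} Suppose that $(r_1,r_2)$ is a connected component of $\{r>0:P>\Pi\}$. By Lemma \ref{shoot}, $rP\to0$ while $r\Pi\to\frac12\tan\theta_\infty$. So $r_2<\infty$, and \eqref{touch} gives $Z(r_2)\ge0$. By Step 3, $Z$ is positive and decreasing on $(r_1,r_2)$. Thus $Z(r_1)>0$.

If $r_1>0$, then $P=\Pi$ and $(\Pi-P)'\le0$ at $r_1$. This contradicts \eqref{touch}.

If $r_1=0$, then \eqref{bars} holds at $0$ by continuity, so $\bar\tau\le\tau(0)=0$ and $\bar y\ge0$ there. Since $k<1$ by Step 2, we get $Z(0)\le0$. This is again a contradiction.
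\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
If $g>0$, Lemma \ref{upper} gives $gP\le gT/(1+g)<T$. If $g\le0$, then $\cos2\theta<0$ and $|g|<1$, so Lemma \ref{lower} gives $gP\le|g|T<T$.
\end{proof}

\subsection{Uniqueness}
Let $(\xi,\eta)=\gamma\,\partial_\gamma(\log\rho,\theta)$. By \eqref{polar},
\begin{equation}\label{var}
\xi'=-2g\eta,\qquad (r^2\rho^2\eta)'=\eps r^2\rho^p\xi,\qquad \xi(0)=1,\quad\eta(0)=0 .
\end{equation}

\begin{lemma}\label{growth}
If $\gamma\in\Gamma_0$, then $\eta>0$ on $(0,\infty)$, and $|\xi|+\eta\ge C^{-1}r^{-3}\rho^{-2}$ for $r\ge1$.
\end{lemma}

\begin{proof}
Put $\eta_0=rV$ and $\xi_0=(3-prz)/\eps$. This pair satisfies the second equation in \eqref{var}. Since $(rz)'=2r(T+g\theta')$, we have
\[
\xi_0'=-2g\eta_0-2qr(T-gP).
\]
So the Wronskian $M=r^2\rho^2(\xi\eta_0-\xi_0\eta)$ satisfies $M(0)=0$ and
\[
M'=2qr^3\rho^2(T-gP)\,\eta,\qquad \Big(\frac\eta{\eta_0}\Big)'=\frac{\eps M}{r^4\rho^p}.
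\]
By \eqref{var}, $\eta>0$ for small $r>0$. As long as $\eta>0$, Proposition \ref{key} shows that $M$ is positive and increasing, and then $\eta/\eta_0$ increases. Hence $\eta>0$ everywhere, and $M\ge M(1)>0$ for $r\ge1$. The lower bound follows because $|\xi_0|+\eta_0\le Cr$ for $r\ge1$.
\end{proof}

\begin{lemma}\label{cross}
If $\gamma\in\Gamma_0$ and $\tilde\gamma\neq\gamma$ is close to $\gamma$, then $\tilde\gamma\in\Gamma_+$ when $\tilde\gamma>\gamma$, and $\tilde\gamma\in\Gamma_-$ when $\tilde\gamma<\gamma$.
\end{lemma}

\begin{proof}
Mark the solution starting from $\tilde\gamma$ with a tilde. Put $X=\log(\tilde\rho/\rho)$ and $Y=\tilde\theta-\theta$. For $r\ge1$ we have $|X'|\le4|Y|$ and
\[
Y'=\tilde V-V+2\Big[\sin(\theta+\tilde\theta)-\frac{\cos(\theta+\tilde\theta)}r\Big]\sin Y .
\]
Since $\theta\to\theta_\infty$, there are $c_0>0$ and $R_0\ge1$ with the following property: whenever $r\ge R_0$ and $\tilde\theta\in[0,\pi/2]$, the last term equals $c(r)Y$ with $c(r)\ge2c_0$. Fix $K>\max\{4/c_0,4/\kappa\}$.

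If $|\xi|\ge K\eta$ held for all large $r$, then \eqref{var} would give $|\xi|+\eta\le Ce^{4r/K}$. This contradicts Lemma \ref{growth}. So there is $R\ge R_0$ with
\[
|\xi(R)|<K\eta(R),\qquad 2V(R)\le\min\{c_0/K,\,1-\omega\}.
\]
Take $\tilde\gamma$ close enough to $\gamma$. Then $\tilde v>0$ on $[0,R]$, $\tilde\theta(R)\in(0,\pi/2)$ and $\tilde V(R)\le2V(R)$. Moreover $|X(R)|<K|Y(R)|$, and $Y(R)$ has the sign of $\tilde\gamma-\gamma$.

For $r\ge R$, as long as $\tilde\theta\in[0,\pi/2]$, both $V$ and $\tilde V$ are nonincreasing. Hence $|\tilde V-V|\le c_0|X|/K$. In the cone $|X|\le K|Y|$ we then have
\[
|Y|'\ge c_0|Y|,\qquad |X'|\le4|Y|<K|Y|' .
\]
So the cone is invariant, and $|Y|$ grows exponentially until $\tilde\theta$ reaches $0$ or $\pi/2$. If $Y>0$, then $\tilde\theta$ reaches $\pi/2$ and $\tilde\gamma\in\Gamma_+$. If $Y<0$, then $\tilde\theta$ reaches $0$. At that point $\tilde{\mathcal H}=\tilde\rho^2(\frac2p\tilde V+\omega-1)<0$, so $\tilde\gamma\in\Gamma_-$.
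\end{proof}

\subsection{Existence}

\begin{lemma}\label{over}
If $\omega\in I_p$, then $\Gamma_+$ contains all large $\gamma$.
\end{lemma}

\begin{proof}
As $\gamma\to\infty$, the rescaled solution $\gamma^{-1}(v,w)(\gamma^{-\eps}r)$ converges locally uniformly to the solution of the massless system
\[
v_0'=-\rho_0^\eps w_0,\qquad w_0'+\frac2rw_0=\rho_0^\eps v_0,\qquad v_0(0)=1,\quad w_0(0)=0 .
\]

Let $p<3$. Zeros of $v_0$ are simple, so it suffices to show that $v_0$ has one. If it has none, then $0<\theta_0<\pi/2$ for $r>0$. The massless version of \eqref{poh} is $N_0'=-\delta r^2\rho_0^p<0$. So both terms in
\[
\theta_0'=\frac{\rho_0^\eps}q+\frac{|N_0|}{r^3\rho_0^2}
\]
are positive, and both are integrable on $(1,\infty)$. In particular, $\theta_0$ increases to a limit. Since $\theta_0'=\rho_0^\eps-r^{-1}\sin2\theta_0$, this limit is $\pi/2$. Then $r\rho_0'/\rho_0=-2\sin^2\theta_0\to-2$, so $r^3\rho_0^2\to0$. This contradicts the integrability of the second term.

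Let $p=3$ and $\omega>-\frac12$. Now $\rho_0=(1+r^2/9)^{-1}$ and $\tan\theta_0=r/3$, and
\[
\int_0^\infty r^2\rho_0^2(\cos2\theta_0-\omega)\,dr=-\frac{27\pi}4\Big(\omega+\frac12\Big)<0 .
\]
Choose $R$ so large that the integral over $(0,R)$ is negative and $\cos2\theta_0(R)<\omega$. By \eqref{poh} with $\delta=0$, for large $\gamma$ we have
\[
N<0,\qquad 0<\theta<\pi/2,\qquad \cos2\theta<\omega\qquad\text{at }r=R/\gamma .
\]
While these inequalities hold, $N'<0$ and $\theta'=V/3-P>0$. If $\theta$ stayed below $\pi/2$, then $\theta'=V+\omega-\cos2\theta-2T$ would have a positive lower limit, which is absurd. So $\gamma\in\Gamma_+$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
If $\omega\in I_p$, the disjoint open sets $\Gamma_\pm$ are both nonempty. Hence $\Gamma_0\ne\emptyset$.

By Lemma \ref{cross}, the closed set $\Gamma_0$ is discrete. If it had two points, it would have two consecutive ones. The open interval between them would be covered by $\Gamma_+$ and $\Gamma_-$, and by Lemma \ref{cross} it would meet both. This is impossible, so $\Gamma_0=\{\gamma_\omega\}$. It follows that
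\begin{equation}\label{intervals}
\Gamma_-=(0,\gamma_\omega),\qquad\Gamma_+=(\gamma_\omega,\infty).
\end{equation}
The properties of the profile are in Lemma \ref{shoot}.

Finally, let $p=3$ and $\omega\le-\frac12$. By \eqref{poh}, a nodeless wave would satisfy
\[
\big(\tfrac12r^3\rho^2-N\big)'=r^2\rho^2\big(\tfrac12+\omega-r\sin2\theta\big)<0 .
\]
But $\frac12r^3\rho^2-N$ vanishes both at $0$ and at $\infty$.
\end{proof}

\section{Nondegeneracy}\label{S4}

In this section $u=u_\omega=(v,-w\hat x)$. Recall that $v,w>0$, $v'<0$ and $V'=-\eps Vz<0$ on $(0,\infty)$. We use without further comment that $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^1$. Lower bounds proved on this subspace extend to $H^1$ by Fatou's lemma.

\subsection{The linear problem}
Let $\mathbf L=-ix\times\nabla$. Then
\[
\sigma\cdot\nabla=(\sigma\cdot\hat x)\big(\partial_r-r^{-1}\sigma\cdot\mathbf L\big).
\]
The eigenvalues of $\sigma\cdot\mathbf L$ on $L^2(S^2,\C^2)$ are the integers $n\ne-1$. The eigenspaces for $n=0$ and $n=-2$ are $\HH$ and $\hat x\HH$ \cite[Section 4.6]{Thaller}. Expand $f$ in a real orthonormal eigenbasis. For any radial $V$, the number $Q_V(f)$ is then the sum, over the coefficients $F$ of $f$, of
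\begin{equation}\label{waves}
Q_n(F)=\int_0^\infty\Big[\frac1a\Big(F'-\frac nrF\Big)^2-bF^2\Big]r^2\,dr .
\end{equation}

\begin{lemma}\label{linear}
$Q_V(f)\ge0$ for all $f\in H^1(\R^3,\HH)$, with equality only for $f\in v\HH$.
\end{lemma}

\begin{proof}
For $F\in C_c^\infty(0,\infty)$ and any locally Lipschitz function $\mu$, integration by parts gives
\begin{gather*}
Q_n(F)=\int_0^\infty\Big[\frac1a\Big(F'-\frac nrF-a\mu F\Big)^2+m_nF^2\Big]r^2dr,\\
m_n=-\mu'-\frac{2(n+1)}r\mu-a\mu^2-b .
\end{gather*}

For $n\ge0$, take $\mu=-w/v$. By \eqref{ode}, $m_n=2nw/(rv)$. This is positive for $n\ge1$. For $n=0$, the square vanishes only if $F$ is a multiple of $v$.

For $n\le-2$, take $\mu=\max\{b,0\}\,v/(aw)$. Where $b<0$, we have $m_n=-b>0$. Where $b>0$, the system \eqref{ode} and $(b/a)'=2V'/a^2$ give
\[
m_n=-\frac{2V'v}{a^2w}-\frac{2(n+2)}r\mu>0 .
\]
Since $b$ has only one zero, $m_n>0$ almost everywhere.
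\end{proof}

\subsection{Spin rotations}
For a vector field $\mathbf f\in H^1(\R^3,\R^3)$, put $\Omega=\hat x\cdot\curl\mathbf f$ and
\[
\mathcal R(\mathbf f)=Q_V(\mathbf f)-\int\frac{\eps V\sin^2\theta}{a^2}\,\Omega^2 .
\]

\begin{lemma}\label{spin}
$\mathcal R(\mathbf f)\ge0$, with equality only if $\mathbf f=v\mathbf c$ for a constant $\mathbf c\in\R^3$.
\end{lemma}

\begin{proof}
Expand $\mathbf f$ in vector spherical harmonics as $\mathbf f=\mathbf f^{P}+\mathbf f^{T}$. The part $\mathbf f^P$ is built from $Y_{lj}\hat x$ and $\nabla_SY_{lj}$, and
\[
\mathbf f^T=\sum_{l\ge1}\sum_j\frac{\Psi_{lj}(r)}{r\sqrt{\Lambda_l}}\,\hat x\times\nabla_SY_{lj},\qquad\Lambda_l=l(l+1).
\]
Here the $Y_{lj}$ are real orthonormal spherical harmonics. The two types of fields are orthogonal on every sphere, and $\curl$ exchanges them. In particular, $\mathbf f^P$ does not contribute to $\Omega$. Moreover, $\dive\mathbf f^T=0$ and
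\[
\curl\Big(\frac\Psi r\,\hat x\times\nabla_SY_{lj}\Big)=-\frac{\Lambda_l\Psi}{r^2}Y_{lj}\,\hat x-\frac{\Psi'}r\nabla_SY_{lj}.
\]
By \eqref{Df} we obtain
\[
\mathcal R(\mathbf f)=Q_V(\mathbf f^P)+\sum_{l,j}\int_0^\infty\Big[\frac{\Psi_{lj}'^2}a+\frac{\Lambda_l}{ar^2}\Big(1-\frac{\eps V}a\sin^2\theta\Big)\Psi_{lj}^2-b\Psi_{lj}^2\Big]dr .
\]
The first term is covered by Lemma \ref{linear}. Since $\eps\le1$ and $V<a$, the coefficient of $\Lambda_l$ is positive. So it suffices to show that the integral with $\Lambda_l$ replaced by $2$ is positive for $\Psi\neq0$.

Let $\Psi_0=rw>0$. By \eqref{ode},
\[
\Psi_0'=rbv-w,\qquad\Psi_0''=rV'v-ab\Psi_0+\frac2{r^2}\Psi_0 .
\]
Using $a-b=2$, $V'=-\eps Vz$ and the definition of $z$, we get
\begin{align*}
-\Big(\frac{\Psi_0'}a\Big)'+\Big[\frac2{ar^2}\Big(1-\frac{\eps V}a\sin^2\theta\Big)-b\Big]\Psi_0
&=\frac{\eps V}{a^2}\Big[z(2rv+w)-\frac{2w}r\sin^2\theta\Big]\\
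&=\frac{\eps V}{a^2}\big(2rzv+w\sin2\theta\big)=:G_0>0 .
\end{align*}
The substitution $\Psi=\Psi_0\varphi$ now bounds the integral from below by $\int_0^\infty(G_0/\Psi_0)\Psi^2\,dr$.
\end{proof}

\subsection{The second variation}
We have $-\eps V\rho^{-2}t^2=\min_W\big[\frac{\rho^2}{\eps V}W^2-2Wt\big]$. Insert this in $\mathfrak q$ with $t=\langle u,h\rangle$, and exchange the pointwise maximum in $k$ with the minimum in $W$. This gives $Q(f)=\min_W\mathcal Q(f,W)$, where
\[
\mathcal Q(f,W)=\int\frac1a|Df+Ww\hat x|^2-b|f|^2-2Wvf_0+\frac{\rho^2}{\eps V}W^2 .
\]
The minimum is taken over real $W$ with $\rho V^{-1/2}W\in L^2$, and it is attained.

\begin{lemma}\label{squares}
Let $f=f_0+\mathbf f\in H^1$. Put $\zeta=f_0/v'$ and $\widetilde W=W-V'\zeta$. Then
\begin{multline}\label{sos}
\mathcal Q(f,W)=\int\frac1a\big(v'\partial_r\zeta+w\widetilde W\big)^2+\int\frac{|\nabla_Sf_0|^2-2f_0^2}{ar^2}\\
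+\int\frac{\rho^2}{\eps V}\Big(\widetilde W+\frac{\eps Vw}{a\rho^2}\,\Omega\Big)^2+\mathcal R(\mathbf f).
\end{multline}
\end{lemma}

\begin{proof}
We have $|v''/v'|\le C(1+1/r)$, and $\rho V^{-1/2}V'/v'$ is bounded. By Hardy's inequality, all terms are therefore continuous in $f\in H^1$. So we may assume $f\in C_c^\infty(\R^3\setminus\{0\})$.

By \eqref{Df}, the only terms that couple $\mathbf f$ to $(f_0,W)$ are
\[
2\int\frac1a(\nabla f_0+Ww\hat x)\cdot\curl\mathbf f=2\int\Big(\frac{V'}{a^2}f_0+\frac waW\Big)\Omega=2\int\frac wa\widetilde W\Omega .
\]
Thus
\begin{equation}\label{split}
\mathcal Q(f,W)=\mathcal Q(f_0,W)+2\int\frac wa\widetilde W\Omega+Q_V(\mathbf f).
\end{equation}
Differentiating \eqref{ode} gives
\[
v''=-V'w-aw',\qquad w''+\frac2rw'=V'v+bv'+\frac{2w}{r^2}.
\]
Let $Y=v'\partial_r\zeta+w\widetilde W$. Then $\partial_rf_0+Ww=Y-aw'\zeta$. Expand the integrand of $\mathcal Q(f_0,W)$ and use $\rho^2V'/(\eps V)=vv'+ww'$. The terms containing the product $\zeta\widetilde W$ cancel, and what remains is
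\[
\frac{Y^2}a+\frac{|\nabla_Sf_0|^2}{ar^2}+\frac{\rho^2}{\eps V}\widetilde W^2-v'w'\,\partial_r(\zeta^2)+\big[aw'^2-bv'^2+V'(ww'-vv')\big]\zeta^2 .
\]
After an integration by parts, the coefficient of $\zeta^2$ is
\[
r^{-2}(r^2v'w')'+aw'^2-bv'^2+V'(ww'-vv')=\frac{2v'w}{r^2}=-\frac{2v'^2}{ar^2}.
\]
Insert this in \eqref{split} and complete the square in $\widetilde W$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Write $H^1(\R^3,\HH)=X_0\oplus X_1$. Here $X_0$ consists of the real radial functions, and $X_1$ of those $f$ whose real part has mean zero on every sphere centered at the origin. The form $Q$ is invariant under $f(x)\mapsto f(-x)$ and under $f(x)\mapsto\mathbf qf(\bar{\mathbf q}x\mathbf q)\bar{\mathbf q}$ for $|\mathbf q|=1$. Averaging over this group is the projection onto $X_0$ along $X_1$. Hence the two subspaces are $Q$-orthogonal.

\emph{The subspace $X_1$.} Here $\int_{S^2}|\nabla_Sf_0|^2\ge2\int_{S^2}f_0^2$ for almost every $r$. By Lemmas \ref{spin} and \ref{squares}, $Q\ge0$ on $X_1$.

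If $Q(f)=0$, all four terms in \eqref{sos} vanish for the minimizing $W$. The last one gives $\mathbf f=v\mathbf c$, so $\Omega=0$. The third then gives $\widetilde W=0$, and the first gives $\partial_r\zeta=0$. The second shows that $\zeta=\mathbf d\cdot\hat x$ for some $\mathbf d\in\R^3$. Thus $f=\mathbf d\cdot\nabla v+v\mathbf c$. These are exactly the upper components of the tangent vectors of $\mathcal O_\omega$, and those vectors lie in $\ker L_u$.

\emph{The subspace $X_0$.} Here $Q$ is the Sturm--Liouville form
\[
Q(f)=4\pi\int_0^\infty\Big[\frac{(f'+\eps V\sin\theta\cos\theta\,f)^2}{a+\eps V\sin^2\theta}-(b+\eps V\cos^2\theta)f^2\Big]r^2dr .
\]
Its Euler--Lagrange equation is the linearization of \eqref{ode}, with the second component eliminated. The solutions of the linearized system that are square integrable near the origin are the multiples of
\[
(\dot v,\dot w)=\gamma\partial_\gamma(v,w)=(\xi v-\eta w,\ \xi w+\eta v).
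\]
Indeed, for such a solution $r^2$ times the second component tends to $0$, and the integral equations then determine it from its value at $0$. By Lemma \ref{growth}, $|(\dot v,\dot w)|\ge C^{-1}r^{-3}\rho^{-1}\to\infty$. So $Q$ has no null vector in $X_0$.

At a zero of $\dot v$ we have $\xi=\eta w/v>0$, by Lemma \ref{growth}. Hence $\dot w>0$ there, and
\[
\dot v'=-a\dot w-\eps V\xi w<0 .
\]
So $\dot v$ has at most one zero. The substitution $f=\dot v\varphi$ shows that $Q(f)\ge0$ for all $f\in X_0$ that vanish at this zero, and for all $f\in X_0$ if there is no zero. Thus the negative index of $Q$ on $X_0$ is at most one. It equals one because $Q(v)<0$.

The theorem now follows from Lemma \ref{index}(1).
\end{proof}

\section{Solutions with radial density}\label{S5}

In this section $u=(\phi,\chi)$ is a solution of Morse index one, and $\rho=|u|$ is radial. We do not assume that $\rho$ is monotone. Let $\mathcal K=\ker(\mathscr D-\omega-V)\subset H^1$. Its elements are continuous. They are the pairs $(f,Df/a)$ with $f$ in the null space of $Q_V$.

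\begin{lemma}\label{rankone}
We have $Q_V\ge0$. Moreover, for each $h\in\mathcal K$, the function $\langle u,h\rangle$ is a constant multiple of $\rho^2$.
\end{lemma}

\begin{proof}
Suppose that $Q_V(f)<0$. Then $Q_V(sf+t\phi)=s^2Q_V(f)$, and by Lemma \ref{index}(2), $Q$ is negative definite on $\spn\{f,\phi\}$. This contradicts the assumption on the index.

Now let $h\in\mathcal K$ be independent of $u$. If $\mathfrak b$ were positive definite on $\spn\{u,h\}$, then $Q$ would be negative definite on the two-dimensional space of upper components, again by Lemma \ref{index}(2). So $\mathfrak b(h-tu)=0$ for some $t\in\R$, that is, $\langle u,h\rangle=t\rho^2$.
\end{proof}

\begin{lemma}\label{jhalf}
The upper component $\phi$ contains only the partial waves $n=0$ and $n=-2$.
\end{lemma}

\begin{proof}
Let $J=\mathbf L+\frac12\sigma$, acting on both components. Since $V$ is radial, $e^{-itJ_3}u\in\mathcal K$. So $\langle u,e^{-itJ_3}u\rangle=c(t)\rho^2$ for some number $c(t)$.

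On the $x_3$-axis, $e^{-itJ_3}$ acts as the matrix $e^{-it\sigma_3/2}$. The function $\rho$ does not vanish identically on this axis. Hence $c(t)=\cos(t/2)$. Integrating over $\R^3$, we see that the spectral measure of $J_3$ in the state $u$ is carried by $\{\pm\frac12\}$. Thus $J_3^2u=\frac14u$.

The same holds for $J_1$ and $J_2$, so $J^2u=\frac34u$. Since $J^2=(\sigma\cdot\mathbf L+1)^2-\frac14$, we conclude that $n+1=\pm1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Regard $a$ and $b$ as given functions. Let $(v,w)$ solve the \emph{linear} system \eqref{ode} with $v(0)=1$.

We claim that $v>0$. If $v(r_0)=0$, then $f=v\mathbf 1_{\{r<r_0\}}$ satisfies $Q_V(f)=0$. Since $Q_V\ge0$, we get $(f,Df/a)\in\mathcal K$. But $Df/a$ jumps at $r=r_0$, a contradiction.

By \eqref{waves} and $Q_V\ge0$, each partial wave of $\phi$ lies in the null space of $Q_V$. Suppose that a wave with $n=-2$ is present. Then $\mathcal K$ contains an element $(-F\hat x,G)$ with real radial $F,G$, and
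\[
F'+\frac2rF=aG,\qquad G'=-bF,\qquad F(0)=0,\quad G(0)=1 .
\]
The truncation argument above gives $F>0$ on $(0,\infty)$.

Put $S=vG+wF$ and $\Xi=r^3S-r^2(vF-wG)$. The two systems give
\[
S'=-\frac4rwF,\qquad\big(r^2(vF-wG)\big)'=2r^2(vG-wF),
\]
and therefore
\[
\Xi'=r^2S,\qquad\Xi(0)=0,\qquad S(0)=1 .
\]
At a first zero of $S$ we would have $\Xi>0$. But where $S=0$, we have $\Xi=-r^2F(v^2+w^2)/v<0$. Hence $S>0$ everywhere, and $\Xi$ is positive and increasing.

The polar angles of $(v,w)$ and of $(F,-G)$ both satisfy $\vartheta'=\omega-\cos2\vartheta+o(1)$ as $r\to\infty$. Both stay in $(-\pi/2,\pi/2)$. So each converges to $\theta_\infty$ or to $-\theta_\infty$. In the first case the solution decays exponentially, and in the second it grows exponentially. Since $(F,G)$ is square integrable, it decays, and $G/F\to-\tan\theta_\infty$.

If $(v,w)$ also decays, then $\Xi\to0$, which is impossible. If it grows, then
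\[
\frac S{vF}=\frac GF+\frac wv\to-2\tan\theta_\infty<0,
\]
which contradicts $S>0$.

So only waves with $n=0$ occur, and each of their coefficients is a multiple of $v$. Thus $u=(v,-w\hat x)\mathbf q$ for some nonzero $\mathbf q\in\HH$. Since $v>0$, this is a nodeless wave. The statement on ground states follows from Lemma \ref{index}(3) and Theorem \ref{T1}.
\end{proof}

\section{The global branch}\label{S6}

\begin{proof}[\textbf{Proof of Theorem \ref{T4}}]
(1) The conditions defining $\Gamma_\pm$ are open in $(\gamma,\omega)$. By \eqref{intervals}, $\gamma_\omega$ is continuous, so $u_\omega$ depends continuously on $\omega$, locally uniformly in $x$. Since $V$ is decreasing, \eqref{trap} shows that the exponential decay is locally uniform in $\omega$. Thus $\omega\mapsto u_\omega$ is continuous in $L^2\cap L^\infty$ and, by the equation, in $H^1$.

Fix $\omega_0\in I_p$, and let $K=\ker L_{u_{\omega_0}}$. Let $K^\perp$ be its orthogonal complement in $L^2$, and let $\mathsf P$ be the projection onto $K^\perp$. The operator $L_{u_{\omega_0}}$ is a self-adjoint, relatively compact perturbation of $\mathscr D-\omega_0$. So it is an isomorphism from $H^1\cap K^\perp$ onto $K^\perp$.

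The map $u\mapsto|u|^\eps u$ is $C^1$ from $H^1$ to $L^2$. By the implicit function theorem, the zeros of
\[
(\omega,u)\mapsto\mathsf P\big[(\mathscr D-\omega)u-|u|^\eps u\big],\qquad u\in H^1\cap K^\perp,
\]
near $(\omega_0,u_{\omega_0})$ form a $C^1$ graph over $\omega$. By Theorem \ref{T2}, $K$ is spanned by the functions $\partial_ju_{\omega_0}$ and $u_{\omega_0}e_j$. Every $u_\omega$ is orthogonal to these, so the graph is $\omega\mapsto u_\omega$.

For the same reason, any function close to $u_{\omega_0}$ can be moved into $K^\perp$ by a symmetry close to the identity. So every solution $(\omega,u)$ near $(\omega_0,u_{\omega_0})$ has $u\in\mathcal O_\omega$. This proves that the set in (1) is open in the solution set. It is clearly connected. It is closed in $I_p\times H^1$, because the translations stay bounded along any convergent sequence.

(2) Let $\mathfrak j=\Jr''(u_\omega^+)$. For $h\in E^+$ we have
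\[
\mathfrak q(h)\le\tfrac12\mathfrak j[h,h]\le(h,(\mathscr D-\omega)h)_{L^2}.
\]
So $\mathfrak j$ is a compact perturbation of a coercive form. By Theorem \ref{T2} and Lemma \ref{index}, it is nonnegative on the hyperplane \eqref{tangent}, and its null space is the tangent space of $\mathcal O_\omega^+$. Hence it is coercive on the part of that hyperplane which is $H^{1/2}$-orthogonal to $\mathcal O^+_\omega$.

Let $h\in\mathcal N$ be close to $\mathcal O_\omega^+$. After a symmetry, we may assume that $u_\omega^+$ is a nearest point. Then $d=h-u_\omega^+$ is orthogonal to $\mathcal O_\omega^+$ at $u_\omega^+$. Moreover,
\[
0=\Jr'(h)[h]=\mathfrak j[u_\omega^+,d]+o(\|d\|),
\]
so $d$ lies within $o(\|d\|)$ of the subspace on which $\mathfrak j$ is coercive. Taylor's formula gives the claim.

(3) We restore $m$ and $c$. Action ground states exist \cite{Ding,CDG}, and they form a set that is invariant under the symmetries. By Theorem \ref{T3}, it suffices to show the following: for any sequence of ground states $u_c$ with $c\to\infty$, the density is radial about some point along a subsequence.

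We use the theorem of \cite{CDG} on the nonrelativistic limit of action ground states. After passing to a subsequence and applying symmetries, it gives $u_c\to\bar u=(U,0)$ in $H^1$. Here $U$ is the positive radial solution of $-\Delta U/2m+\lambda U=U^{p-1}$. The explicit symbol of the resolvent shows that
\[
G_c=(\mathscr D_c-mc^2+\lambda)^{-1}\longrightarrow G_\infty=\tfrac12(I+\beta)(-\Delta/2m+\lambda)^{-1}\quad\text{in }\mathcal L(L^2,H^1).
\]
Put $\Phi_c(u)=u-G_c(|u|^\eps u)$. Then $\Phi_\infty'(\bar u)$ is a compact perturbation of the identity on $H^1$. By \cite{Kwong,Weinstein}, its kernel is $K_0=\spn\{\partial_j\bar u,\bar ue_j\}$. So it is bounded below on $H^1\cap K_0^\perp$. It follows that, for large $c$, the map $\Phi_c$ has at most one zero in a fixed small ball of $H^1\cap K_0^\perp$ centered at $\bar u$.

After a further symmetry, $u_c$ is this zero. The rotations $u(x)\mapsto\mathbf q\,u(\bar{\mathbf q}x\mathbf q)\,\bar{\mathbf q}$ preserve both the equation and the ball. Therefore they fix $u_c$, and $|u_c|$ is radial.
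\end{proof}

\end{document}
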